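\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,thmtools,enumerate}
\declaretheorem[name=Theorem,numberwithin=section]{thm}
\declaretheorem[name=Proposition,numberlike=thm]{prop}
\declaretheorem[name=Lemma,numberlike=thm]{lem}
\declaretheorem[name=Definition,style=definition,qed=$\blacktriangle$,numberlike=thm]{dfn}
\declaretheorem[name=Example,style=definition,qed=$\blacktriangle$,numberlike=thm]{ex}
\declaretheorem[name=Assumption,style=definition,numberlike=thm]{ass}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}
\def\Gt{{\rm G}_2}\def\SO{{\rm SO}}\def\CY{{\rm CY}}
\def\vp{\varphi}\def\si{\sigma}\def\Ga{\Gamma}\def\la{\lambda}
\def\de{\delta}\def\ga{\gamma}\def\al{\alpha}\def\be{\beta}
\def\om{\omega}\def\Om{\Omega}\def\ze{\zeta}\def\ka{\kappa}
\def\ve{\varepsilon}\def\vt{\vartheta}\def\pd{\partial}\def\sm{\setminus}
\def\cI{\mathcal I}\def\cE{\mathcal E}\def\cN{\mathcal N}\def\cL{\mathcal L}
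\def\cU{\mathcal U}\def\cC{\mathcal C}\def\cA{\mathcal A}\def\cK{\mathcal K}
\def\nm#1{\Vert #1\Vert}
\begin{document}
\def\d{{\rm d}}\def\th{\theta}
\def\Re{\mathop{\rm Re}}\def\Im{\mathop{\rm Im}}

\title{Compact torsion-free $\Gt$-manifolds from\\ harmonic 1-forms with zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a compact torsion-free $\Gt$-orbifold with singularities $\R^3\times(\R^4/\{\pm1\})$ along a 3-manifold $L$. Joyce and Karigiannis resolved $M$ to a torsion-free $\Gt$-manifold when $L$ carries a harmonic 1-form without zeros. We prove that it is enough for the zeros to be nondegenerate. The 1-form may have transverse zeros, and it may be two-valued, vanishing like a square root along a link.

Along the link we glue in a family of non-flat Calabi--Yau metrics on $\C^3$. The proof rests on explicit formulas for a family of Eguchi--Hanson spaces with small torsion, and on a uniform estimate for the projection onto exact 3-forms. Each transverse zero is first replaced by a small branching circle, keeping the metric on $L$ fixed.
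\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{s1}

Compact 7-manifolds with holonomy $\Gt$ are constructed by gluing. Joyce \cite{Joyce} resolved flat orbifolds, and Kovalev \cite{Kov} and Corti--Haskins--Nordstr\"om--Pacini \cite{CHNP} formed twisted connected sums. Joyce and Karigiannis \cite{JK} begin with a torsion-free $\Gt$-orbifold $M$ which need not be flat, such as the quotient of a $\Gt$-manifold by an involution. Its singular set is a 3-manifold $L$. They replace each normal cone $\R^4/\{\pm1\}$ by an Eguchi--Hanson space, whose size and preferred complex structure are read off from a harmonic 1-form $\la$ on $L$.

Their theorem requires that $\la$ have no zeros, since the Eguchi--Hanson space degenerates where $\la=0$. This is restrictive. A closed 1-form without zeros exists only if $L$ fibres over the circle \cite{Tisch}.

Later work retains this requirement. Platt \cite{Pl1,Pl2} sharpened the estimates for such resolutions. Majewski \cite{Maj} treated other isotropy groups and ${\rm Spin}(7)$-orbifolds, for gluing data which define a smooth ALE space at every point. Chiu--Platt--Spicer \cite{CPS} found harmonic 1-forms without zeros on real loci of some Calabi--Yau 3-folds. Langlais--Majewski \cite{LM} built noncompact Calabi--Yau metrics intended as models for degenerate gluing data. We know of no earlier existence theorem for compact holonomy $\Gt$ manifolds in which $\la$ may vanish.

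In \cite[\S8(vi)]{JK} it is suggested that a transverse zero should give a conical singularity, to be resolved afterwards. A second route comes from Donaldson's work on adiabatic limits \cite{Don1,Don2}. One allows $\la$ to be two-valued, like $\Re(z^{1/2}\d z)$ near a link $K\subset L$, and along $K$ one inserts the Calabi--Yau metric on $\C^3$ of Li, Conlon--Rochon and Sz\'ekelyhidi \cite{Li1,CR,Sz}. Yan \cite{Yan2} introduced the replacement of transverse zeros by small branching circles, and proposed to combine it with this conjectural gluing. We carry out the second route.

Our main result is the following. The terminology is explained in \S\ref{s22}. An ordinary harmonic 1-form is the case in which $K$ is empty and the line bundle $\cI$ is trivial.

\begin{thm}\label{main}
Let $(M,\vp,g)$ be a compact connected torsion-free $\Gt$-orbifold whose singular set is a closed $3$-manifold $L$, near which $M$ is locally modelled on $\R^3\times(\R^4/\{\pm1\})$. Let $(K,\cI,\la)$ be a $\Z_2$-harmonic $1$-form on $L$ which is nondegenerate along $K$. Suppose that the zeros of $\la$ in $L\sm K$ are transverse, and let $n\ge0$ be their number.

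Then there are a compact $7$-manifold $N$ and, for all small $t>0$, a torsion-free $\Gt$-structure $\tilde\vp_t$ on $N$ and a continuous map $\pi_t:N\to M$, with the following properties.
\begin{enumerate}[\rm(a)]
\item There is a link $K'\subset L$, the union of $K$ with one small circle near each zero, such that $\pi_t$ is an $S^2$-bundle over $L\sm K'$ and is bijective over the rest of $M$. As $t\to0$, $(\pi_t)_*\tilde\vp_t\to\vp$ uniformly on compact subsets of $M\sm L$.
\item We have $\pi_1(N)\cong\pi_1(M)$ and
\[
b^2(N)=b^2(M)+n_0,\qquad b^3(N)=b^3(M)+b^1(L\sm K;\cI)+n-n_1.
\]
Here, of those components of $L$ which miss $K$ and on which $\cI$ is trivial, $n_0$ contain no zero of $\la$ and $n_1$ contain a zero.
\item The holonomy of $\tilde\vp_t$ is $\Gt$ if and only if $\pi_1(M)$ is finite.
\end{enumerate}
\end{thm}

The existence statements of \cite[Th.~1.1, \S6.5, \S6.6]{JK} are the case $K=\emptyset$, $n=0$. We do not treat degenerate zeros; see \S\ref{s8}.

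The smallest length scale in $N$ is $\de=t^{4/3}$, attained along $K'$. Joyce's existence theorem \cite[Th.~11.6.1]{Joyce} would need torsion smaller than $\de^{7/2}$ in $L^2$, while ours is about $t^4=\de^3$. The proof uses three ingredients.
\begin{enumerate}[(i)]
\item Away from $K'$ we give explicit closed forms whose torsion has no first-order term. They take the place of the fibrewise elliptic problem in \cite[\S5]{JK}, and give the size $\de^3$.
\item We differentiate the equation along $K'$. This lowers the exponent needed from $\frac72$ to $3$.
\item We prove a Hardy inequality for closed 3-forms near $K'$. This lowers the exponent slightly below $3$, which suffices.
\end{enumerate}

Section \ref{s2} collects the results that we quote. In \S\ref{s3}--\S\ref{s5} we assume $n=0$. We construct closed $\Gt$-structures away from $K$ in \S\ref{s3}, extend them across $K$ in \S\ref{s4}, and remove the torsion in \S\ref{s5}. In \S\ref{s6} we reduce the general case to $n=0$. Examples are given in \S\ref{s7}, and open questions in \S\ref{s8}.
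\smallskip

\noindent{\bf Notation.} We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ if also $B\lesssim A$. Constants never depend on $t$, or on the gluing radius $R$ of \S\ref{s43}. We often omit wedge signs, and write $\th_{12}$ for $\th_1\wedge\th_2$. We fix a smooth $\ze:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The group $\pi_1(M)$ is that of the underlying space. Definitions and examples end with $\blacktriangle$.
\smallskip

\noindent{\bf Convention.} Signs and orientations are those of \cite{Joyce,JK}.

\section{Background material}\label{s2}

\subsection{$\Gt$-structures with small torsion}\label{s21}

A positive 3-form $\vp$ on a 7-manifold determines a metric and a 4-form $\Theta(\vp)=*\vp$. It is torsion-free if $\d\vp=\d\Theta(\vp)=0$. A compact connected torsion-free $\Gt$-manifold has holonomy $\Gt$ exactly when its fundamental group is finite \cite[Prop.~10.2.2]{Joyce}. For small $\chi$,
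\begin{equation}\label{theta}
\Theta(\vp+\chi)=*\vp+*\bigl(\tfrac43\pi_1+\pi_7-\pi_{27}\bigr)\chi+F_\vp(\chi),
\end{equation}
where $F_\vp(\chi)$ is a smooth pointwise function of $(\vp,\chi)$ vanishing to second order at $\chi=0$ \cite[Prop.~10.3.5]{Joyce}. The next criterion is Joyce's \cite[\S10.3]{Joyce}. We include the proof of the version we use.

\begin{prop}\label{crit}
There is a universal $\epsilon>0$ with the following property. On a compact $7$-manifold let $\vp$ be a closed positive $3$-form, $\psi$ a closed $4$-form, and $\chi$ a closed $3$-form of class $C^{1,1/2}$. Put
\[
\cE=\Theta(\vp)-\psi,\qquad \cN(\chi)=*\bigl[(1+\tfrac13\langle\chi,\vp\rangle)\cE+F_\vp(\chi)\bigr].
\]
If $|\cE|,|\chi|\le\epsilon$ and $\d^*\chi=\d^*\cN(\chi)$, then $\vp+\chi$ is smooth and torsion-free.
\end{prop}

\begin{proof}
The equations for $\chi$ form a quasilinear first-order system with injective symbol, so $\chi$ is smooth. Put $\tilde\vp=\vp+\chi$, $\tilde\psi=\Theta(\tilde\vp)$ and $q=\frac13\langle\chi,\vp\rangle$, and write $2{*}\pi_7\chi=\al\wedge\vp$. By \eqref{theta},
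\[
\tilde\psi=(1+q)\psi+\al\wedge\vp+*(\cN(\chi)-\chi),
\]
so $\d\tilde\psi=\d q\wedge\psi+\d\al\wedge\vp$.

From now on use the metric and splittings of $\tilde\vp$. Put $X^2=\nm{\d q}_{L^2}^2+\nm{\d\al}_{L^2}^2$ and $\pi_7\d\al=*(v\wedge\tilde\psi)$. As $\tilde\vp$ is closed, $\pi_7\d\tilde\psi=0$, which gives $\nm{\d q+2v}_{L^2}\lesssim\epsilon X$. The identities $\int\d q\wedge\d\al\wedge\psi=0$ and $\int\d\al\wedge\d\al\wedge\vp=0$ give
\[
|\langle\d q,v\rangle_{L^2}|\lesssim\epsilon X^2,\qquad
\bigl|2\nm{\pi_7\d\al}_{L^2}^2-\nm{\pi_{14}\d\al}_{L^2}^2\bigr|\lesssim\epsilon X^2 .
\]
Together these give $X^2\lesssim\epsilon X^2$. Hence $X=0$ and $\d\tilde\psi=0$.
\end{proof}

\subsection{$\Z_2$-harmonic 1-forms}\label{s22}

\begin{dfn}
Let $L$ be a closed oriented Riemannian 3-manifold. Let $K\subset L$ be a smooth link, possibly empty, and $\cI$ a flat Euclidean line bundle on $L\sm K$ with monodromy $-1$ around each meridian of $K$. A \emph{$\Z_2$-harmonic $1$-form} is a bounded $\cI$-valued 1-form $\la$ with $\d\la=\d^*\la=0$. It is \emph{nondegenerate along $K$} if $|\la|\gtrsim{\rm dist}(\cdot,K)^{1/2}$ near $K$. A zero in $L\sm K$ is \emph{transverse} if $\nabla\la$ is invertible there.
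\end{dfn}

Let $y$ be arc length on $K$ and $\hat z$ a complex Fermi coordinate, with $(\Re\hat z,\Im\hat z,y)$ oriented. By \cite{Don2} and \cite[\S4]{He}, near $K$ we have
\[
\la=\d\bigl(\Re(B(y)\hat z^{3/2})+O(|\hat z|^2)\bigr)
\]
with $B$ smooth. The estimate is \emph{conormal}: it persists after applying any vector fields tangent to $K$. Nondegeneracy means that $B$ has no zeros. In that case put $h=(\frac32|B|)^{2/3}$, and define a new normal coordinate $z$ by $\frac23h^3z^{3/2}=B\hat z^{3/2}$. It is determined up to a cube root of unity. Then ${\rm dist}(\cdot,K)=h|z|$ and, with conormal errors,
\begin{equation}\label{normal}
g_L=\d y^2+h(y)^2|\d z|^2+O(|z|),\qquad \la=h(y)^3\Re(z^{1/2}\d z)+O(|z|).
\end{equation}

Every class in $H^1(L\sm K;\cI)$ has a unique closed and coclosed $L^2$ representative. In general it is unbounded, and $K$ must be moved to correct this.

\begin{thm}[Donaldson \cite{Don2}]\label{don}
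Let $(K,\cI,\la)$ be $\Z_2$-harmonic on $(L,g)$ and nondegenerate along $K\ne\emptyset$. For each metric $g'$ in a $C^\infty$ neighbourhood of $g$ there is a unique link $K(g')$, in a fixed $C^\infty$ neighbourhood of $K$, such that the $L^2$ harmonic representative $\la'$ of $[\la]$ on $(L\sm K(g'),g')$ is bounded. The link $K(g')$ depends smoothly on $g'$. Moreover $|\la'|\gtrsim{\rm dist}(\cdot,K(g'))^{1/2}$ on a fixed neighbourhood of $K$.
\end{thm}

The smooth dependence is part of the Nash--Moser implicit function theorem used in \cite{Don2}. The last assertion holds because, by the Schauder estimates there, $B$ varies continuously and the remainder is of higher order, locally uniformly in the data.

\subsection{A Calabi--Yau metric on $\C^3$}\label{s23}

For $w\in\C^3$ put $z=w_1^2+w_2^2+w_3^2$ and
\[
\Om=-2\,\d w_1\d w_2\d w_3,\qquad \varrho=(|z|^2+|w|)^{1/2},\qquad
\Phi_\infty=\tfrac12|z|^2+\sqrt2\,(|w|^2+\varrho)^{1/2}.
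\]

\begin{thm}[Li \cite{Li1}, {\cite[\S2]{Li2}}; see also \cite{CR,Sz}]\label{li}
There is a complete K\"ahler metric $\om=i\pd\bar\pd\Phi$ on $\C^3$ with $\frac16\om^3=\frac i8\Om\wedge\bar\Om$ such that, outside a compact set,
\[
|\nabla^k(\Phi-\Phi_\infty)|\le C_{k,\ga}\,\varrho^{-1+\ga}|w|^{-k/2}\qquad\text{for all $k\ge0$ and $\ga>0$.}
\]
Norms and derivatives are those of the asymptotic metric $i\pd\bar\pd\Phi_\infty$.
\end{thm}

We have rescaled Li's coordinates and potential. His regularization of $|z|$ differs slightly from $\varrho$, which changes $\Phi_\infty$ by a term obeying the same estimate. The functions $\Phi(w)$ and $\Phi(e^{2\pi i/3}w)$ solve the same Monge--Amp\`ere equation, and their difference tends to zero. By the maximum principle they agree. Thus
\[
\vp^\CY=\d y\wedge\om+\Re\Om,\qquad \psi^\CY=\Theta(\vp^\CY)=\tfrac12\om^2-\d y\wedge\Im\Om
\]
define a $\Z_3$-invariant torsion-free $\Gt$-structure on $\R\times\C^3$.

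\section{$\Gt$-structures away from the branching link}\label{s3}

The following holds throughout \S\ref{s3}--\S\ref{s5}.

\begin{ass}\label{ass}
The data $(M,\vp,g)$ and $(K,\cI,\la)$ are as in Theorem \ref{main}, and $\la$ has no zeros in $L\sm K$. We write $\psi=\Theta(\vp)$ and $\de=t^{4/3}$.
\end{ass}

\subsection{A coframe on the normal bundle}\label{s31}

The singular set $L$ is totally geodesic and associative \cite[\S2.7]{JK}. Let $\nu$ be its normal bundle, which is locally defined up to sign. The exponential map identifies a neighbourhood of $L$ in $M$ with one in $\nu/\{\pm1\}$. Let $r$ be the radius, and put $s=r^2/4$.

The form $\vp$ identifies $TL$ with $\Lambda^2_+\nu$. Let $W=\Lambda^2_-\nu$, suitably oriented. Since $\SO(4)/\{\pm1\}=\SO(3)\times\SO(3)$, the projectivization of $\nu$ is the bundle of oriented isometries $u:T_xL\to W_x$. So we may write points as $(x,s,u)$.

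Take a local oriented orthonormal frame $e_i$ of $TL$, with coframe $\th_i$. Using Levi-Civita connections, define $TL$-valued 1-forms $\Ga=\sum\Ga_ie_i$ and $\si=\sum\si_ie_i$ by
\[
\nabla e_i=e_i\times\Ga,\qquad u^{-1}(\nabla u)e_i=e_i\times\si .
\]
Write $\hat\th_1=\th_{23}$ and $\hat\si_1=\si_{23}$, and so on cyclically. The structure equations are the cyclic permutations of
\begin{equation}\label{struct}
\begin{gathered}
\d\th_1=\th_2\Ga_3-\th_3\Ga_2,\qquad \d\hat\th_1=\hat\th_3\Ga_2-\hat\th_2\Ga_3,\\
\d\si_1=\hat\si_1+\si_2\Ga_3-\si_3\Ga_2+\mathcal R_1 ,
\end{gathered}
\end{equation}
where the curvature terms $\mathcal R_i$ are bounded combinations of the $\hat\th_j$. A form has \emph{type} $(i,j)$ if it has degree $i$ in $\d s,\si_1,\si_2,\si_3$ and degree $j$ in $\th_1,\th_2,\th_3$.

On a fibre, the flat hyperK\"ahler forms are $\d(s\si_i)$. Put
\begin{align*}
\vp^\nu&=\th_{123}-\textstyle\sum\th_i(\d s\,\si_i+s\hat\si_i),&
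\tilde\vp^\nu&=\th_{123}+\d\bigl(s\textstyle\sum\th_i\si_i\bigr),\\
\psi^\nu&=s\,\d s\,\si_{123}-\textstyle\sum\hat\th_i(\d s\,\si_i+s\hat\si_i),&
\tilde\psi^\nu&=\d\bigl(\tfrac12s^2\si_{123}-s\textstyle\sum\hat\th_i\si_i\bigr).
\end{align*}
These are smooth on $\nu$, and $\psi^\nu=\Theta(\vp^\nu)$. By \eqref{struct}, $\tilde\vp^\nu-\vp^\nu$ and $\tilde\psi^\nu-\psi^\nu$ are curvature terms of order $r^2$. As $L$ is totally geodesic, the Jacobi equation shows that the derivative of the exponential map agrees with radial parallel transport up to order $r^2$. Since $\vp,\psi$ are parallel, $\vp-\vp^\nu$ and $\psi-\psi^\nu$ are also of order $r^2$. Radial integration, as in \cite[\S3.5]{JK}, gives smooth forms $\eta,\eta'$ vanishing to third order along $L$, with
\[
\vp=\tilde\vp^\nu+\d\eta,\qquad\psi=\tilde\psi^\nu+\d\eta'.
\]

\subsection{The resolution $N^\circ$ and its standard charts}\label{s32}

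Call a frame on $L\sm K$ \emph{adapted} if $\th_1=\pm\la/|\la|$. For such a frame put $f_i=u(e_i)$ and $v=sf_2$. Then $(f_1,v)$ is a point of $TS^2$, where $S^2\subset W_x$ is the unit sphere. Adjoining the zero section $v=0$ resolves the normal cone. A change of adapted frame rotates $v$ about $f_1$, and possibly changes the signs of both. So we obtain a smooth manifold $N^\circ\to M\sm K$, in which $L\sm K$ is replaced by an $S^2$-bundle $Q$.

We fix finitely many adapted frames away from $K$. Near $K$ we proceed as follows. Extend the frame $(h^{-1}\pd_{\Re z},h^{-1}\pd_{\Im z},\pd_y)$ along $K$ to a frame $E_i$ by radial parallel transport. Write $z=|z|e^{2i\vt}$, and define
\[
e_1^0-ie_2^0=e^{-i\vt}(E_1-iE_2),\qquad e_3^0=E_3.
\]
Let $\exp Z$ be the smallest rotation taking the line $\R e^0_1$ to the line dual to $\la$. By \eqref{normal}, $Z=O(|z|^{1/2})$ conormally. We use the adapted frame $e_i=(\exp Z)e_i^0$. We also trivialize $W$ over the solid tori around $K$.

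Choose a continuous $\ell:L\to[0,1]$ which is smooth and positive on $L\sm K$ and equals $h|z|$ near $K$. Take it so small that $\{s\le4\ell^2\}$ lies in a small tubular neighbourhood of $L$. Define
\[
a=t^2|\la|\asymp t^2\ell^{1/2},\qquad b=(s^2+a^2)^{1/2},\qquad c=b-s=\frac{a^2}{b+s}.
\]
We have $|\nabla a|\lesssim a/\ell$, $|\Ga_i|\lesssim\ell^{-1}$ and $|\nabla\Ga_i|\lesssim\ell^{-2}$.

Near $K$ put $D=(|z|^2+s/h^2)^{1/2}$. Fix a small $D_0>0$, let $\cU=\{D<D_0\}$, and set $D=D_0$ outside $\cU$. Put $D_\de=D+\de$. The local length scale is $\rho=(\de^2+b)^{1/2}$, extended so that $\rho\asymp1$ away from $L$. Then
\begin{equation}\label{rho}
\de^{3/4}D_\de^{1/4}\lesssim\rho\lesssim D_\de .
\end{equation}
For the rest of \S\ref{s3} we work on $\{D\ge R_1\de\}$, for a large fixed $R_1$. There $\rho^2\asymp b$ near $L$. Where also $s\le2\ell^2$, we have $\ell\asymp D$, $\rho\lesssim\ell$ and $a\lesssim R_1^{-3/2}\ell^2$.

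\begin{dfn}\label{charts}
Let $\rho_0$ be the value of $\rho$ at a given point. A \emph{standard chart} is a coordinate cube of small fixed size around that point, with the following coordinates.
\begin{itemize}
\item On the base we use $(y,z/\rho_0)$ if the point lies in $\cU$, and call the chart \emph{long}. Otherwise we use $x/\rho_0$, for coordinates $x$ on $L$.
\item On the fibre we use coordinates of $(f_1,v/\rho_0^2)\in TS^2$ if $s\le\ell^2$, and of $(s/\rho_0^2,u)\in(0,\infty)\times\SO(3)$ if $s>\ell^2$. These points lie in fixed compact sets.
\end{itemize}
All auxiliary coordinates and trivializations come from fixed finite collections. Away from $L$ we use a fixed finite atlas of $M$.

The \emph{chart coframe} consists of the forms $\rho_0\,\d\xi$, where $\xi$ runs over the coordinates, except that in a long chart we use $\d y$ in place of $\rho_0\,\d y$. The \emph{chart metric} makes this coframe orthonormal. In \S\ref{s3}--\S\ref{s5}, for a tensor $T$ on a 7-manifold, $T=O(m)$ means that its components in the chart coframe have $C^k$ norm at most $C_km$ in every standard chart, for every $k$.
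\end{dfn}

A long chart has length about $1$ along $K$, and about $\rho$ in the other six directions. Transition maps between long charts preserve $y$ and are bounded in $C^k$. If $T=O(m)$ is a form, then $\d T=O(m/\rho)$.

The Eguchi--Hanson hyperK\"ahler forms on a fibre are $\d(b\si_1)$, $\d(s\si_2)$, $\d(s\si_3)$. The bolt is a round sphere of area $4\pi a$. Adding the fibre metric to $g_L$ gives, on $\{s>0\}$,
\begin{equation}\label{flat}
g^\flat=g_L+b^{-1}\d s^2+b^{-1}s^2\si_1^2+b(\si_2^2+\si_3^2).
\end{equation}
This is uniformly equivalent to the chart metrics. On the fibres this follows by scaling. The horizontal spaces of $g^\flat$ have bounded slope in the charts, because $b^{1/2}|\Ga|\lesssim1$ where $s\le2\ell^2$.

\subsection{The closed forms $\vp_t^\circ$ and $\psi_t^\circ$}\label{s33}

In an adapted frame define
\begin{align*}
\be&=c(\th_1\si_1-\th_2\Ga_2-\th_3\Ga_3),\\
\be'&=-c(\hat\th_1\si_1-\hat\th_2\Ga_2-\hat\th_3\Ga_3)
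-\frac{sc}2(\Ga_2\hat\si_2+\Ga_3\hat\si_3+2\si_1\Ga_{23})
+\frac{a^2}{2b}\d s\,(\Ga_2\si_2+\Ga_3\si_3).
\end{align*}
These do not depend on the adapted frame, since $\Ga_2e_2+\Ga_3e_3=\nabla e_1\times e_1$ does not. Define closed forms
\begin{equation}\label{circ}
\vp_t^\circ=\vp+\d\bigl[\ze(s/\ell^2)\be-\ze(s/a)\eta\bigr],\qquad
\psi_t^\circ=\psi+\d\bigl[\ze(s/\ell^2)\be'-\ze(s/a)\eta'\bigr].
\end{equation}
They equal $\vp,\psi$ outside $\{s\le2\ell^2\}$.

\begin{lem}\label{smooth}
The forms $\vp_t^\circ,\psi_t^\circ$ extend smoothly across $Q$, and are $O(1)$.
\end{lem}

\begin{proof}
Where $s\ge\ell^2/2$, the brackets in \eqref{circ} are $O(a^2/\rho^3)$, and the claim is clear. Where $s\le\ell^2$, the forms $(1-\ze(s/a))\eta$ and $(1-\ze(s/a))\eta'$ are $O(\rho^3)$. So it is enough to treat $\tilde\vp^\nu+\d\be$ and $\tilde\psi^\nu+\d\be'$ there.

The forms $\tau_i=\si_i+\Ga_i$ satisfy $\nabla f_1=\tau_2f_3-\tau_3f_2$ and its cyclic permutations. The quantities $f_1$, $v$, $sf_3=f_1\times v$, $s^2$ and $b$ are smooth on $N^\circ$. Hence so are
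\[
s\tau_2=\langle\nabla f_1,sf_3\rangle,\qquad s\tau_3=-\langle\nabla f_1,v\rangle,\qquad s^2\tau_1=-\langle\nabla v,sf_3\rangle,
\]
and $\tau_{23}=\frac12\langle f_1,\nabla f_1\times\nabla f_1\rangle$. These are $O(\rho)$, $O(\rho)$, $O(\rho^3)$ and $O(\rho^{-2})$ respectively. Now $\d\tau_1-\tau_{23}$ is the $f_1$-component of the curvature of $W$, and similarly for $\tau_2,\tau_3$. So $\d\si_1$ is smooth and $O(\rho^{-2})$, and
\[
\om_2=\d s\,\tau_2+s\tau_3\si_1,\qquad \om_3=\d s\,\tau_3+s\si_1\tau_2
\]
are smooth and $O(1)$, as they differ from $\d(s\tau_2),\d(s\tau_3)$ by such forms.

Put $\al_1=b\si_1$, and $\al_j=s\tau_j-b\Ga_j$ for $j=2,3$. Define $\Upsilon$ by
\begin{equation}\label{ups}
2\Upsilon=s^2\si_1(\tau_{23}+\Ga_{23})-\sum_{j=2,3}\Ga_j\bigl(b\,\om_j-b^{-1}(s\,\d s)(s\tau_j)\bigr).
\end{equation}
Then $\al_2,\al_3,\Upsilon$ are smooth and $O(\rho)$. Expanding gives
\begin{equation}\label{prim}
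\textstyle s\sum\th_i\si_i+\be=\sum\th_i\al_i,\qquad
\frac12s^2\si_{123}-s\sum\hat\th_i\si_i+\be'=\Upsilon-\sum\hat\th_i\al_i .
\end{equation}
Finally $\al_1=a\si_1+s^2\si_1/(a+b)$, where the second term is smooth and $O(\rho)$. As $a\th_1$ and $a\hat\th_1$ are closed, the first term contributes $-a\th_1\d\si_1$ and $-a\hat\th_1\d\si_1$ to the derivatives of \eqref{prim}. These are smooth and $O(1)$.
\end{proof}

\subsection{Estimating the torsion of $\vp_t^\circ$}\label{s34}

\begin{prop}\label{tors}
If $R_1$ is large, then on $\{D\ge R_1\de\}$ the form $\vp_t^\circ$ is positive, its metric is uniformly equivalent to the chart metrics, and
\[
|\Theta(\vp_t^\circ)-\psi_t^\circ|\lesssim\de^3D^{-1}\rho^{-2}.
\]
\end{prop}

\begin{proof}
We may assume $0<s\le2\ell^2$, and measure with $g^\flat$. Put
\[
\ve=\frac{a^2}{b\ell^2}\asymp\de^3D^{-1}\rho^{-2}\lesssim R_1^{-3/2}.
\]
Write $\equiv$ for equality up to terms of norm $\lesssim\ve$. For $j=2,3$ let $\si_j'=\si_j+(c/b)\Ga_j$, and set
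\begin{gather*}
\om_1'=\tfrac sb\,\d s\,\si_1+b\si_2'\si_3',\qquad \om_2'=\d s\,\si_2'+s\si_3'\si_1,\qquad \om_3'=\d s\,\si_3'+s\si_1\si_2',\\
\textstyle\vp'=\th_{123}-\sum\th_i\om_i',\qquad \psi'=s\,\d s\,\si_1\si_2'\si_3'-\sum\hat\th_i\om_i'.
\end{gather*}
These are the standard $\Gt$ forms in the coframe $\th_i$, $b^{-1/2}\d s$, $b^{-1/2}s\si_1$, $b^{1/2}\si_2'$, $b^{1/2}\si_3'$. So $\psi'=\Theta(\vp')$, and the metric of $\vp'$ is uniformly equivalent to $g^\flat$. We claim that
\begin{equation}\label{claim}
\vp^\nu+\d\be\equiv\vp',\qquad\psi^\nu+\d\be'\equiv\psi'.
\end{equation}

The terms containing no $\Ga_i$, $\d a$ or $\mathcal R_i$ agree, because $s+c=b$. For the next terms we use
\[
\pd_sc=-c/b,\qquad \pd_ac=a/b,\qquad c-a^2/b=-sc/b,\qquad \pd_s(sc)=c^2/b,
\]
and $a^2-c^2=2sc$. The equations $\d\la=\d^*\la=0$ say that $\d a\,\th_1=-a\,\d\th_1$ and $\d a\,\hat\th_1=-a\,\d\hat\th_1$. Let $\be_1'$ be the first of the three terms of $\be'$. Then \eqref{struct} gives
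\begin{align*}
[\d\be]_{1,2}&=-\tfrac{sc}b(\th_2\Ga_3-\th_3\Ga_2)\si_1+c\th_1(\Ga_3\si_2-\Ga_2\si_3)+\tfrac cb\d s\,(\th_2\Ga_2+\th_3\Ga_3),\\
[\d\be_1']_{1,3}&=\tfrac{sc}b(\hat\th_3\Ga_2-\hat\th_2\Ga_3)\si_1+c\hat\th_1(\Ga_3\si_2-\Ga_2\si_3)-\tfrac cb\d s\,(\hat\th_2\Ga_2+\hat\th_3\Ga_3),\\
[\d\be']_{3,1}&=\tfrac{sc}b\d s\,(\Ga_2\hat\si_2+\Ga_3\hat\si_3).
\end{align*}
The right hand sides are exactly $[\vp']_{1,2}$, $[\psi']_{1,3}$ and $[\psi']_{3,1}$.

There remain the terms of $\vp',\psi'$ quadratic in $\Ga$, the component $[\d\be]_{0,3}$, and the components of $\d(\be'-\be_1')$ of types $(2,2)$ and $(1,3)$. We estimate them using
\[
|\d s|=|s\si_1|=b^{1/2}\lesssim\ell,\qquad|\si_2|=|\si_3|=b^{-1/2},\qquad c\le a^2/b,\qquad|\mathcal R_i|\lesssim\ell^{-2}.
\]
Each factor $\Ga_i$ and each derivative along $L$ costs $\ell^{-1}$. So every such term has norm $\lesssim\ve$, unless it contains $\si_1$ without a factor $s$. There are two terms of that kind. One comes from $\pd_s(sc)$, and one from $\d\si_2,\d\si_3$ in the last term of $\be'$. Their sum is
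\[
\frac{a^2-c^2}b\,\d s\,\si_1\Ga_{23}=\frac{2c}b\,\d s\,(s\si_1)\Ga_{23}\equiv0 .
\]
This proves \eqref{claim}.

Fix a large $C_0$. If $s\le C_0a$ then $s\lesssim\ve$, so all the terms of order $r^2$ in \S\ref{s31} are $\equiv0$. Hence $\vp_t^\circ\equiv\vp'$ and $\psi_t^\circ\equiv\psi'$. If $C_0a\le s\le\ell^2$ then $\vp_t^\circ=\vp+\d\be$ and $\psi_t^\circ=\psi+\d\be'$. Here $|\d\be|\lesssim a^2/s^2$ is small, and $|\vp-\vp^\nu|\,|\d\be|\lesssim a^2/s\lesssim\ve$. Therefore
\[
\Theta(\vp+\d\be)-\Theta(\vp)\equiv\Theta(\vp^\nu+\d\be)-\Theta(\vp^\nu)\equiv\d\be'.
\]
If $\ell^2\le s\le2\ell^2$ then $\vp_t^\circ\equiv\vp$ and $\psi_t^\circ\equiv\psi$, since $a^2/\rho^4\lesssim\ve$. In each case the assertions follow.
\end{proof}

\section{$\Gt$-structures on the resolution $N$ of $M$}\label{s4}

\subsection{Comparing the flat model with $\R\times\C^3$}\label{s41}

The \emph{model} is the construction of \S\ref{s3} applied to the flat orbifold over $L=\C_z\times\R_y$, with
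\[
\la=\Re(z^{1/2}\d z),\qquad t=h=1,\qquad\ell=|z|,\qquad D^2=|z|^2+s .
\]
Call the resulting forms $\vp^\infty,\psi^\infty$. Lemma \ref{smooth} and Proposition \ref{tors} apply to them, since $\ell\le1$ was used only to absorb curvature terms. In the model,
\[
a^2=|z|,\qquad\th_1+i\th_2=e^{i\vt}\d z,\qquad\th_3=\d y,\qquad\Ga_1=\Ga_2=0,\qquad\Ga_3=\d\vt .
\]
Let $E=E_1-iE_2$. For a large constant $R_0$ define
\begin{equation}\label{w}
p=s+\tfrac12c\,\ze\Bigl(\frac s{|z|^2+R_0^2}\Bigr),\qquad w=u\Bigl(pE+\frac z{4p}\bar E\Bigr)\in\C^3 .
\end{equation}
Then $\sum w_j^2=z$. We take $R_1\ge2R_0$.

\begin{lem}\label{wlem}
The map $(y,w)$ is a homeomorphism from the model $N^\circ$ to $\R\times(\C^3\sm\{0\})$. It is a diffeomorphism from $\{D\ge R_1\}$ onto its image.
\end{lem}

\begin{proof}
As $c\le|z|^{1/2}$ and $R_0$ is large, $\pd_sp\ge\frac14$. So $p$ increases from $|z|^{1/2}/2$ to $\infty$ with $s$. The map $(z,p,u)\mapsto w$ is a diffeomorphism from $\{p>|z|^{1/2}/2\}$ to $\{|w|^2>|z|\}$. Indeed $4p^2=|w|^2+(|w|^4-|z|^2)^{1/2}$, and $u(E)$ is then found linearly from $w,\bar w$. Where the cutoff equals $1$ we have
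\begin{equation}\label{w2}
w=e^{i\vt}(bf_1-isf_2)=e^{i\vt}(bf_1-iv),
\end{equation}
the usual diffeomorphism of $TS^2$ with a smooth affine quadric. Finally $p$ is smooth on $\{s>0\}$, except at points with $z=0$ and $s\le2R_0^2$.
\end{proof}

We identify the two spaces. We add finitely many standard charts, products of a $y$-interval with a chart of $\C^3$, to cover $\{D\le R_1\}$. The rotation $z\mapsto e^{2\pi i/3}z$ of the base preserves $\pm\la$, and induces $w\mapsto e^{-2\pi i/3}w$.

\begin{prop}\label{match}
On $\{D\ge R_1\}$ we have $\vp^\CY-\vp^\infty=\d\mu$ and $\psi^\CY-\psi^\infty=\d\mu'$. The forms $\mu,\mu'$ are smooth, $\Z_3$-invariant, independent of $y$, and $O(D^{-1+\ga}\rho^{-1})$ for every $\ga>0$.
\end{prop}

\begin{proof}
First suppose $s\le|z|^2$. Differentiating \eqref{w2} gives
\[
e^{-i\vt}\d w=Af_1+Bf_2+(b\si_2+is\si_1)f_3,
\]
where $A=\d b-i\al_3$ and $B=-i\,\d s+s\,\d\vt-b\tau_3$. So $A$ is a complex linear 1-form, whence $\al_3=-2\Im\pd b$. Also
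\[
\d z=2e^{2i\vt}(bA-isB),\qquad\d\bigl[e^{i\vt}(b\si_1-is\si_2)\bigr]=e^{i\vt}(A\si_1+B\si_2).
\]
Multiplying these shows that $\Om=\d[e^{i\vt}\d z\,(b\si_1-is\si_2)]$. This computation uses only $b^2-s^2=|z|$. It therefore holds everywhere with $p\pm|z|/4p$ in place of $b,s$. Thus
\[
\Om=\d\Lambda,\qquad\Lambda=\d z\wedge\Bigl(p\,\si\cdot E+\frac z{4p}\,\si\cdot\bar E\Bigr).
\]
Put $\xi=\Im\pd(\Phi-\frac12|z|^2)$, so that $\om=\th_{12}+\d\xi$. Then
\begin{align*}
\vp^\CY&=\th_{123}+\d[\Re\Lambda-\d y\,\xi],&
\vp^\infty&=\th_{123}+\d[s\textstyle\sum\th_i\si_i+\ze\be],\\
\psi^\CY&=\d[\tfrac12\xi\,\d\xi+\th_{12}\xi+\d y\Im\Lambda],&
\psi^\infty&=\d[\tfrac12s^2\si_{123}-s\textstyle\sum\hat\th_i\si_i+\ze\be'],
\end{align*}
where $\ze=\ze(s/|z|^2)$. Let $\mu,\mu'$ be the differences of the bracketed forms.

We have $\varrho\asymp D$ and $|w|\asymp\rho^2$. Where $s\le|z|^2$, the identity $|w|^2+|z|=2b^2$ gives $\Phi_\infty=\frac12|z|^2+2b+O(D^{-1})$. Where $s\ge|z|^2/2$, we have $p=s+O(D^{-1})$ and $\Phi_\infty=\frac12|z|^2+2s+O(D^{-1})$. So at infinity the asymptotic metric is $O(1)$ and equivalent to the chart metrics, and Theorem \ref{li} says that $\Phi-\Phi_\infty=O(D^{-1+\ga})$.

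Where $s\le|z|^2$, it follows that $\xi=-\al_3+O(D^{-1+\ga}\rho^{-1})$. There we have exactly
\[
\Re\Lambda=\th_1\al_1+\th_2\al_2,\qquad\d y\Im\Lambda=-\hat\th_1\al_1-\hat\th_2\al_2 ,
\]
and by \eqref{ups},
\[
\al_3\,\d\al_3-2\Upsilon=(a/b)\,\d\vt\,\d a\,(s\tau_3)=O(D^{-1}\rho^{-1}).
\]
Now \eqref{prim} shows that $\mu,\mu'$ are smooth across $Q$ and satisfy the estimate.

Where $s\ge|z|^2/2$ we have $\rho\asymp D$, and $\ze\be$, $\ze\be'$ and $\Lambda-s\,\d z\,(\si\cdot E)$ are $O(D^{-2})$. Since $\Om$ determines the complex structure, the latter differs from the flat one by $O(D^{-3})$. Hence $\xi=-s\si_3+O(D^{-2+\ga})$. Substituting gives $\mu,\mu'=O(D^{-2+\ga})$.
\end{proof}

\subsection{The resolution $N$ of $M$}\label{s42}

We return to $M$, and mark the model coordinates with primes. Let $\cC\to K$ be the flat $\C^3$-bundle with coordinates $(y,w)$, in which $w$ changes by $e^{-2\pi i/3}$ when $z$ changes by $e^{2\pi i/3}$. Define $\Psi_t$, from the part of $N^\circ$ over $\cU$ to $\cC$, by applying \eqref{w} to
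\begin{equation}\label{Psi}
z'=z/\de,\qquad s'=s/(\de h)^2,\qquad u'=u\circ\exp\bigl(\ze(s/\ell^2)Z\bigr).
\end{equation}
Then $D=\de D'$ and $\rho\asymp\de\rho'$. Where $s\le\ell^2$ we have $f_i'=u'(e_i^0)=f_i$, so $\Psi_t$ extends over $Q$. By Lemma \ref{wlem} it is a homeomorphism onto $\{0<D'<D_0/\de\}$, and a diffeomorphism on $\{D\ge R_1\de\}$.

Let $N$ be the union of $\{D>R_1\de\}\subset N^\circ$ and $\{D'<D_0/\de\}\subset\cC$, glued by $\Psi_t$. It is a compact 7-manifold. Its diffeomorphism type is independent of $t$, because the gluing map depends smoothly on $t$. Topologically $N=N^\circ\cup K$. So there is a continuous map $\pi_t:N\to M$, with fibre $S^2$ over $L\sm K$ and a point elsewhere.

On $\cC$ we use the standard charts of the model, with coframes $(\d y,\de\rho_0'\,\d\xi)$. By \eqref{Psi}, the transition maps between these and the long charts of $N^\circ$ preserve $y$, and they and their inverses are bounded in $C^k$. So the notation $O(m)$ extends to all of $N$.

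\begin{prop}\label{top}
We have $\pi_1(N)\cong\pi_1(M)$ and $b^k(N)=b^k(M)+b^{k-2}(L\sm K;\cI)$.
\end{prop}

\begin{proof}
The first claim follows from Smale's theorem \cite{Smale}, as the fibres of $\pi_t$ are simply connected manifolds. Changing the sign of $e_1$ acts on $f_1\in S^2$ by the antipodal map. So the only higher direct image of the constant sheaf $\R$ is in degree 2, and it is $\cI$ extended by zero. This gives a long exact sequence
\[
\cdots\to H^k(M)\to H^k(N)\to H_c^{k-2}(L\sm K;\cI)\to H^{k+1}(M)\to\cdots .
\]
The map $\pi_t^*$ is injective, since $\pi_t$ has degree one and $M$ satisfies real Poincar\'e duality. Compact supports may be dropped, because the tori around $K$ have no cohomology with coefficients in $\cI$.
\end{proof}

\subsection{The closed forms $\vp_t$ and $\psi_t$ on $N$}\label{s43}

Let $\chi=\chi_1+\d y\,\chi_2$ be a $k$-form on $\R\times\C^3$ which is $\Z_3$-invariant and independent of $y$. We transfer it to $\cC$ by
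\[
S_t\chi=(\de h)^k\chi_1+(\de h)^{k-1}\d y\,\chi_2 .
\]
Pointwise $S_t$ is a linear change of frame, so it commutes with $\Theta$. Also
\begin{equation}\label{dS}
\d S_t\chi=(\de h)^{-1}S_t\d\chi+k\,\d(\log h)\wedge S_t\chi .
\end{equation}
We call a family of $k$-forms $\chi_1+\d y\,\chi_2$ on a fixed subset of $\cC$ \emph{negligible} if $\de^{-k}\chi_1$ and $\de^{1-k}\chi_2$ tend to $0$ in $C^\infty_{\rm loc}$ as $t\to0$. If $\chi$ is negligible, so is $\de\,\d\chi$.

\begin{lem}\label{conv}
The forms $\vp_t^\circ-S_t\vp^\infty$ and $\psi_t^\circ-S_t\psi^\infty$ are negligible on $\{D'>R_1\}$.
\end{lem}

\begin{proof}
They are $O(1)$ by Lemma \ref{smooth}. By Arzel\`a--Ascoli it is enough to prove convergence on the dense set $\{z'\ne0,\ s'>0\}$. There $a/(\de h)^2\to|z'|^{1/2}$ and $Z\to0$, by \eqref{normal}, while $s/\ell^2=s'/|z'|^2$. The connection forms of $TL$ and $W$ in the smooth trivializations are $O(1)$. Hence $\th_i$, $\de h\Ga_i$ and $\de h\si_i$ differ negligibly from the transfers of the corresponding model forms. The forms $\eta/\de$ and $\eta'/\de$ are negligible. Now substitute into \eqref{circ} and use \eqref{dS}.
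\end{proof}

For large $R$ let $\ze_R=\ze(|z'|/R)\,\ze(s'/R^2)$. It equals $1$ for $D'\le R$ and $0$ for $D'\ge3R$. On the model define closed forms
\[
\vp^R=\vp^\infty+\d(\ze_R\mu),\qquad\psi^R=\psi^\infty+\d(\ze_R\mu'),
\]
extended by $\vp^\CY,\psi^\CY$ on $\{D'\le R\}$. By Propositions \ref{tors} and \ref{match} they are $O(1)$, and $\vp^R$ is positive with metric equivalent to the chart metrics, uniformly in $R$. The error $\Theta(\vp^R)-\psi^R$ vanishes for $D'\le R$, and has norm $\lesssim(D')^{-1+\ga}(\rho')^{-2}$ elsewhere.

\begin{prop}\label{approx}
Fix $\ga\in(0,\frac1{10})$. For each large $R$ and all $t\le t(R,\ga)$ there are closed forms $\vp_t,\psi_t$ on $N$, and a compact set $\cK_R\subset\cC$ independent of $t$, with these properties.
\begin{enumerate}[\rm(a)]
\item Outside $\cK_R$ they equal $\vp_t^\circ,\psi_t^\circ$. On $\cK_R$ they differ negligibly from $S_t\vp^R,S_t\psi^R$.
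\item The form $\vp_t$ is positive and bounded in $C^4$ in standard charts, and its metric $g_t$ is equivalent to the chart metrics. The constants are independent of $R,t,\ga$.
\item In each standard chart, $\cE=\Theta(\vp_t)-\psi_t$ satisfies
\[
\nm{\cE}_{C^2}\le C_\ga R^{-\ga/2}(\de/D_\de)^{1-5\ga}(\de/\rho)^2 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Put $\vp^\sharp=\ze_{4R}S_t\vp^R+(1-\ze_{4R})\vp_t^\circ$. By Lemma \ref{conv}, $\vp^\sharp-S_t\vp^R$ is negligible. By \eqref{dS}, $\de\,\d\vp^\sharp$ is negligible. It is supported in $\{D'\le12R\}$.

The Poincar\'e lemma with compact supports \cite[\S4]{BT} gives an operator $H$, on forms supported in a large cube in $\C^3$, with $\d H+H\d=1$ in degrees at most 5. It is continuous in $C^\infty$, and its values are supported in a fixed compact set. Average it over $\Z_3$, and extend it to $\cC$ by $H(\chi_1+\d y\,\chi_2)=H\chi_1-\d y\,H\chi_2$. The homotopy formula persists. So $\vp_t=\vp^\sharp-H\d\vp^\sharp$ is closed. As $H$ lowers degree by one, $H\d\vp^\sharp$ is negligible. Define $\psi_t$ in the same way. This gives (a), with $\cK_R\supset\{D'\le12R\}$.

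For fixed $R$, negligible terms tend to zero in every $C^k$. So (b) holds. Likewise, for each $k$, $\cE$ is bounded in $C^k$ in standard charts once $t\le t(R,k)$. Proposition \ref{tors} and the estimate for $\vp^R$ give, for small $t$,
\[
|\cE|\lesssim R^{-\ga}X,\qquad X=(\de/D_\de)^{1-2\ga}(\de/\rho)^2 .
\]
Interpolation between $C^0$ and $C^k$, with $k\ge2/\ga$, gives $\nm\cE_{C^2}\lesssim(R^{-\ga}X)^{1-\ga}$. By \eqref{rho}, $X^{-\ga}\lesssim(D_\de/\de)^{3\ga}$. This proves (c).
\end{proof}

\section{Torsion-free $\Gt$-structures on $N$}\label{s5}

All norms now refer to $g_t$. Let $\Pi$ be the $L^2$ orthogonal projection onto exact 3-forms on $N$. By Proposition \ref{crit}, it is enough to find a small solution of $\chi=\Pi\cN(\chi)$.

\subsection{A Hardy inequality on the neck}\label{s51}

Let $\cA=\{R_1\de<D<D_0\}\subset N$. The scaling $(z',s')\mapsto(\tau z',\tau^2s')$ shows that the fibres of $\cA\to K$ are homotopy equivalent to $\C^3\sm\{0\}$. Hence $H^2(\cA;\R)=0$.

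\begin{prop}\label{hardy}
For each smooth closed $3$-form $\chi$ on $N$ there is a $2$-form $\eta$ on $\cA$ such that $\d\eta=\chi$ weakly and
\[
\nm{mD^{-1}\eta}_{L^2(\cA)}\le C\nm{m\chi}_{L^2(\cA)}
\]
for every positive continuous function $m$ of $D$. The constant is independent of $\chi,m,R,t$.
\end{prop}

\begin{proof}
The inequality is invariant under scaling. So we divide lengths by $\de$, write $y$ for $y/\de$, and drop the primes on the model coordinates. We may replace the metric by the model metric $g^\flat$ of \eqref{flat}.
\smallskip

\noindent{\bf Step One.} The group $G=\SO(3)\times{\rm U}(1)$ acts linearly on $w$. It contains the monodromy of $\cC$ in its centre, so it acts on $\cA$. The first factor rotates the frame $f_i$, and the second translates $\vt$ and fixes the $f_i$. The action preserves $g^\flat$ and $D$. Its generators have length $\lesssim|z|+b^{1/2}\lesssim D$.

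Let $\bar\chi$ be the average of $\chi$ over $G$. Write each $g\in G$ as $\exp X_g$, with $X_g$ bounded and measurable in $g$. Cartan's formula gives $\chi-\bar\chi=\d\eta_1$, where
\[
\eta_1=-\int_G\int_0^1\exp(\tau X_g)^*(\iota_{X_g}\chi)\,\d\tau\,\d g .
\]
This satisfies the inequality. Since $\nm{m\bar\chi}_{L^2}\le\nm{m\chi}_{L^2}$, it remains to treat $\bar\chi$. We first work on $\{z\ne0,\ s>0\}$.
\smallskip

\noindent{\bf Step Two.} By invariance, $\bar\chi$ is a polynomial in the $\si_i$. Its coefficients are forms in $(y,|z|,s,\vt)$ which are invariant under translation of $\vt$. Now $(\vt+\pi,-f_1,-f_2,f_3)$ and $(\vt,f_1,f_2,f_3)$ describe the same point. So $\bar\chi$ is even in $(\si_1,\si_2)$, and we have an orthogonal decomposition
\[
\bar\chi=\chi_0\si_{123}+\si_{12}\chi_1+\si_3\chi_2+\chi_3 .
\]
As $\d\si_3=\si_{12}$, closedness gives $\d\chi_0=0$, $\chi_2=-\d\chi_1$ and $\d\chi_3=0$. The form $\bar\chi$ is bounded, while $|\si_{123}|=s^{-1}b^{-1/2}$ blows up as $s\to0$. So $\chi_0=0$. Thus $\bar\chi=\d\eta_2+\chi_3$ with $\eta_2=\si_3\chi_1$, and
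\[
|\eta_2|=sb^{-1/2}|\si_{12}\chi_1|\le D|\bar\chi| .
\]

\noindent{\bf Step Three.} Use coordinates $(y,D,x,\vt)$, where $x=|z|^2\in(0,D^2)$ and $s=D^2-x$. The forms $\d y,\d D,\d\vt$ are orthogonal, with lengths $\asymp1,1,x^{-1/2}$. The volume density is a constant times $D(D^2-x)$, and
\[
|\pd_x|^2=\frac1{4x}+\frac1b\le\frac{D^2}{x(D^2-x)} .
\]
Write
\[
\chi_3=\d\vt\,(\d x\,\xi+k_0\,\d y\,\d D)+k_1\,\d x\,\d y\,\d D,
\]
where $\xi$ is a combination of $\d y$ and $\d D$. Since $\chi_3$ is bounded, $\xi$ stays bounded and $k_0\to0$ as $x\to0$. Since $\chi_3$ is closed, the exterior derivative of $\xi$ in $(y,D)$ is $\pd_xk_0\,\d y\,\d D$. Hence $\chi_3=\d\eta_3$ weakly, where
\[
\eta_3=-\d\vt\wedge\int_0^x\xi\,\d x'+\Bigl(\int_{D^2/2}^xk_1\,\d x'\Bigr)\d y\,\d D .
\]

Fix $(y,D)$, and put $J=\int_0^{D^2}|\chi_3|^2(D^2-x)\,\d x$. We have $|\xi|^2/x+k_1^2\lesssim|\pd_x|^2|\chi_3|^2$. The Cauchy--Schwarz inequality gives
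\begin{align*}
|\eta_3|^2&\lesssim\frac Jx\int_0^x\frac{D^2\,\d x'}{(D^2-x')^2}+J\,\Bigl|\int_{D^2/2}^x\frac{D^2\,\d x'}{x'(D^2-x')^2}\Bigr|\\
&\lesssim\frac J{D^2-x}+\frac J{D^2}\log\frac{D^2}x .
\end{align*}
Therefore $\int_0^{D^2}|\eta_3|^2(D^2-x)\,\d x\lesssim D^2J$, which gives the inequality for $\eta_3$.

So $\eta=\eta_1+\eta_2+\eta_3$ lies in $L^2$, and $\d\eta=\chi$ away from the codimension two submanifolds $\{z=0\}$ and $\{s=0\}$. Logarithmic cutoffs around these have gradients tending to zero in $L^2$. Hence $\d\eta=\chi$ on all of $\cA$.
\end{proof}

\subsection{Estimating the projection onto exact forms}\label{s52}

For $\ka>0$ let $m=(\de/\bar D)^\ka$, where $\bar D$ is $D$ truncated below at $2R_1\de$ and above at $D_0/2$. Then $m\asymp(\de/D_\de)^\ka$ is Lipschitz, $\d m$ is compactly supported in $\cA$, and $|\d m|\lesssim\ka m/D$.

Let $V=\ze_{D_0/4\de}\,\pd_y$, where $\pd_y$ is taken in the coordinates $(y,w)$ of $\cC$, and extend it by zero to $N$. It equals $\pd_y$ on $\{D\le D_0/4\}$. In the charts of $\cC$, $\cL_{\pd_y}$ just differentiates components in $y$. The cutoff has bounded gradient. So Proposition \ref{approx}(b) gives $|\cL_V\vp_t|+|\cL_Vg_t|\lesssim1$. If $K=\emptyset$, then $m$ is constant and $V=0$.

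For forms on $N$ define
\[
\nm\chi_*=\nm\chi_{C_\rho^{1,1/2}}+\de^{-3}\bigl(\nm{m\chi}_{L^2}+\nm{m\cL_V\chi}_{L^2}\bigr).
\]
The first term is the supremum of the scale-invariant $C^{1,1/2}$ norms on balls whose radius is a small fixed multiple of $\rho$. The next proof adapts two standard devices: Agmon's weighted estimates, and commutation with tangential vector fields.

\begin{prop}\label{proj}
There is $\ka\in(0,\frac14]$, independent of $R,t,\ga$, such that $\nm{\Pi\xi}_*\lesssim\nm\xi_*$ for all smooth $3$-forms $\xi$.
\end{prop}

\begin{proof}
Put $\chi=\Pi\xi=\d\eta_0$.
\smallskip

\noindent{\bf Step One.} Take $\eta$ from Proposition \ref{hardy}, and set
\[
\chi'=m^2\chi+\d(m^2)\wedge\eta=\d(m^2\eta_0)+\d(m^2)\wedge(\eta-\eta_0).
\]
As $H^2(\cA;\R)=0$, the form $\eta-\eta_0$ has an $L^2_{\rm loc}$ primitive on $\cA$. So $\chi'$ is weakly exact on $N$, and is orthogonal to the smooth coclosed form $\xi-\chi$. Proposition \ref{hardy} gives $\nm{m^{-1}\d(m^2)\wedge\eta}_{L^2}\le C\ka\nm{m\chi}_{L^2}$, with $C$ independent of $\ka$. Hence
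\[
(1-C\ka)\nm{m\chi}_{L^2}^2\le\langle\chi,\chi'\rangle=\langle\xi,\chi'\rangle\le(1+C\ka)\nm{m\xi}_{L^2}\nm{m\chi}_{L^2}.
\]
Fix $\ka\le\frac14$ with $C\ka\le\frac12$. Then $\nm{m\Pi\xi}_{L^2}\le3\nm{m\xi}_{L^2}$.
\smallskip

\noindent{\bf Step Two.} The form $\cL_V\chi$ is exact, and $\cL_V(*(\xi-\chi))$ is closed. Therefore
\[
\cL_V\chi=\Pi\bigl(\cL_V\xi+*(\cL_V*)(\xi-\chi)\bigr).
\]
The endomorphism $\cL_V*$ is bounded, because $\cL_Vg_t$ is. By Step One,
\begin{equation}\label{l2}
\nm{m\chi}_{L^2}+\nm{m\cL_V\chi}_{L^2}\lesssim\de^3\nm\xi_* .
\end{equation}

\noindent{\bf Step Three.} We have $\d\chi=0$ and $\d^*\chi=\d^*\xi$. By interior Schauder estimates, it is enough to show $\rho^{-7/2}\nm\chi_{L^2(B)}\lesssim\nm\xi_*$ for balls $B$ of radius a small multiple of $\rho$.

Suppose $D\le D_0/8$ at the centre of $B$. Then $B$ lies in a long chart $B'$ of $\cC$ on which $V=\pd_y$, and it occupies a $y$-interval of length $\lesssim\rho$. The one-dimensional Sobolev inequality in $y$ gives
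\[
\nm\chi_{L^2(B)}\lesssim\rho^{1/2}\bigl(\nm\chi_{L^2(B')}+\nm{\cL_V\chi}_{L^2(B')}\bigr).
\]
By \eqref{l2} and \eqref{rho},
\[
\rho^{-7/2}\nm\chi_{L^2(B)}\lesssim(\de/\rho)^3(D_\de/\de)^\ka\nm\xi_*\lesssim(D_\de/\de)^{\ka-3/4}\nm\xi_*\le\nm\xi_* .
\]
Otherwise $\rho\gtrsim\de^{3/4}$ and $m\asymp\de^\ka$. Then \eqref{l2} gives directly
\[
\rho^{-7/2}\nm\chi_{L^2(B)}\lesssim\de^{3/8-\ka}\nm\xi_* .\qedhere
\]
\end{proof}

\subsection{The existence theorem}\label{s53}

\begin{thm}\label{exist}
Under Assumption \ref{ass}, $N$ carries torsion-free $\Gt$-structures $\tilde\vp_t$, with metrics $\tilde g_t$, for all small $t>0$. As $t\to0$ we have the following convergence in $C^0$.
\begin{enumerate}[\rm(i)]
\item On compact subsets of $M\sm L$, $\tilde\vp_t$ converges to $\vp$.
\item For $x\in L\sm K$, the metric $t^{-2}\tilde g_t$ on $\pi_t^{-1}(x)\cong S^2$ converges to the round metric of area $4\pi|\la(x)|$.
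\item Based at the point over $y\in K$, the metric $(t^{4/3}h(y))^{-2}\tilde g_t$ converges on compact sets to the product of $\R$ with the metric of Theorem \ref{li}.
\end{enumerate}
\end{thm}

\begin{proof}
Take $\ga=\ka/10$ in Proposition \ref{approx}. Near $L$, and outside the core $\{D\le R_1\de\}$, the volume form is comparable to $s\,\d s\,\si_{123}\th_{123}$. The core has volume $\lesssim\de^6$. So on the shell $\Sigma_j=\{2^j\de\le D_\de\le2^{j+1}\de\}$ we have
\[
\int_{\Sigma_j}\rho^{-4}\lesssim(2^j\de)^2(1+j).
\]
Proposition \ref{approx}(c) bounds $|\cE|$, $|\cL_V\cE|$ and the local H\"older norms of $\cE$. It gives
\[
\int_{\Sigma_j}m^2\bigl(|\cE|^2+|\cL_V\cE|^2\bigr)\lesssim R^{-\ga}\de^6\,2^{-j(2\ka-10\ga)}(1+j).
\]
As $2\ka-10\ga=\ka>0$, we may sum over $j\ge0$. We obtain $\nm\cE_*\lesssim R^{-\ga/2}$.

The norm $\nm\cdot_*$ dominates the $C^0$ norm, and $\cL_V\vp_t$ is bounded. So the product and chain rules give $\nm{\cN(0)}_*\lesssim\nm\cE_*$ and, for $\nm\chi_*,\nm{\chi'}_*$ small,
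\[
\nm{\cN(\chi)-\cN(\chi')}_*\lesssim\bigl(\nm\cE_*+\nm\chi_*+\nm{\chi'}_*\bigr)\nm{\chi-\chi'}_* .
\]
Let $R$ be large and $t\le t(R,\ga)$. By Proposition \ref{proj}, the smooth forms $\chi_0=0$, $\chi_{k+1}=\Pi\cN(\chi_k)$ converge in $\nm\cdot_*$. The limit $\chi$ satisfies $\d\chi=0$, $\d^*\chi=\d^*\cN(\chi)$ and $\nm\chi_*\lesssim R^{-\ga/2}$. By Proposition \ref{crit}, $\tilde\vp_t=\vp_t+\chi$ is smooth and torsion-free.

Finally let $R=R(t)\to\infty$ slowly. We require that $t\le t(R,\ga)$, that the negligible terms in Proposition \ref{approx}(a) still tend to zero, and that $\pi_t(\cK_R)$ shrinks to $K$. Then $\nm{\tilde\vp_t-\vp_t}_{C^0}\to0$. Statements (i)--(iii) hold for $\vp_t$, by \eqref{circ}, \eqref{claim} and the definition of $\vp^R$ respectively. So they hold for $\tilde\vp_t$.
\end{proof}

\section{Replacing transverse zeros by branching circles}\label{s6}

The aim of this section is the following.

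\begin{prop}\label{circles}
Let $(L,g)$ be a closed connected oriented Riemannian $3$-manifold. Let $(K,\cI,\la)$ be $\Z_2$-harmonic and nondegenerate along $K$, and suppose its zeros $p_1,\dots,p_n$ in $L\sm K$ are transverse, with $n\ge1$. Then for the same metric there is a $\Z_2$-harmonic $1$-form $(K',\cI',\la')$, nondegenerate along $K'$ and with no zeros in $L\sm K'$. Here $K'$ is the union of $K$ with one unknotted circle in a small ball about each $p_j$, up to an arbitrarily small isotopy of $K$. Outside these balls $\cI'\cong\cI$.
\end{prop}

Accordingly, when $K\ne\emptyset$ and $n>0$, the link $K$ in Theorem \ref{main}(a) is understood up to a small isotopy.

The idea of this replacement, and a gluing theorem for it, are due to Yan \cite[Th.~1.3]{Yan2}. We need two points which are not in the statement of that theorem. No other zeros may appear, and when $\cI$ is trivial the circles must satisfy a flux balancing condition. We therefore give a proof, by a different method which uses Theorem \ref{don}.

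\subsection{The local model}\label{s61}

The following functions were found by Donaldson \cite{Don3} and Yan \cite{Yan1}.

\begin{lem}\label{ell}
Let $P$ be a nondegenerate trace-free quadratic form on $\R^3$. Let $q>0$ if $P$ has index $1$, and $q<0$ if it has index $2$. Then there is a two-valued harmonic function $U$, branched along an ellipse, such that $\d U$ is nondegenerate along the ellipse and has no other zeros. At infinity one branch satisfies, with corresponding estimates for derivatives,
\[
U=P+{\rm const}+q|x|^{-1}+O(|x|^{-2}).
\]
\end{lem}

\begin{proof}
Take $h_1,h_2>0$ and $h_3=0$. The map
\[
S^2\times\R\ni(o,\xi)\longmapsto x=\bigl(o_1(h_1^2+\xi^2)^{1/2},\ o_2(h_2^2+\xi^2)^{1/2},\ o_3\xi\bigr)
\]
is a double cover of $\R^3$, branched along the ellipse $o_3=\xi=0$. Put $S=(h_1^2+\xi^2)^{1/2}(h_2^2+\xi^2)^{1/2}$, and define odd functions of $\xi$ by
\[
I_0=\int_0^\xi\frac{\d\xi}S,\qquad I_i=\int_0^\xi\frac{\d\xi}{(h_i^2+\xi^2)S}\quad(i=1,2),\qquad I_3=-\frac1{\xi S}-I_1-I_2 .
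\]
Then $I_3'=1/(\xi^2S)$. Let $U=\sum_{i=1}^3I_ix_i^2-I_0$. The relation $\sum x_i^2/(h_i^2+\xi^2)=1$ and its derivative give
\[
\textstyle\d U=2\sum I_ix_i\,\d x_i,\qquad\sum\pd_i^2U=2(I_1+I_2+I_3)+2/(\xi S)=0 .
\]
We have $I_3x_3=-o_3(S^{-1}+\xi I_1+\xi I_2)$, and the bracket is positive. So $\d U$ vanishes only on the ellipse. Near it, $|\d U|^2\asymp o_3^2+\xi^2$, which is comparable to the distance to the ellipse.

As $\xi\to+\infty$ we obtain the stated expansion, with $q=\frac23$ and
\[
P=A_1x_1^2+A_2x_2^2-(A_1+A_2)x_3^2,\qquad A_i=I_i(\infty)>0 .
\]
The ratio $A_1/A_2$ tends to $\infty$ as $h_1/h_2\to0$, so by symmetry it takes all positive values. Rotating, and multiplying $U$ by a constant, we obtain every $P$, with $q$ of the stated sign. Replacing $U$ by $k^2U(x/k)$, $k>0$, fixes $P$ and multiplies $q$ by $k^3$.
\end{proof}

We shall use Calabi's idea \cite{Cal} of choosing a metric to make a closed form harmonic; compare \cite{CHY}. In dimension three, metrics $g'$ correspond bijectively to positive symmetric endomorphisms $T$ of $T^*L$, by $*_{g'}=*_g\circ T$ on 1-forms. So for a 1-form $\al$ and a 2-form $\varpi$, the condition $*_{g'}\al=\varpi$ is convex in $T$, and can be met wherever $\al\wedge\varpi>0$. If $e=*_g\varpi-\al$ is small compared with $\al$, we take
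\begin{equation}\label{adjust}
T=1+\frac{e\otimes\al+\al\otimes e}{|\al|^2}-\frac{\langle e,\al\rangle\,\al\otimes\al}{|\al|^4}.
\end{equation}
This leaves the metric unchanged where $e=0$.

\begin{lem}\label{double}
Let $U$ be as in Lemma \ref{ell}, and $B\subset\R^3$ a large ball. There is a closed oriented Riemannian $3$-manifold with a $\Z_2$-harmonic $1$-form, containing four disjoint isometric copies of $(B,\pm\d U)$ and no other branching. The copies are permuted transitively by a group $\Z_2^2$ of isometries which preserves the $1$-form up to sign.
\end{lem}

\begin{proof}
The origin has a compact neighbourhood bounded by parts of the level sets $P=\pm1$, and by side faces made of gradient lines of $P$. As $k^{-2}U(kx)\to P$ smoothly away from $0$ when $k\to\infty$, there is such a block for $U$ which contains $B$ in its interior.

The closed form $\varpi=*\d U$ is invariant under the gradient flow. So near the boundary of the block we have collar coordinates $(U,\xi_1,\xi_2)$, with $\varpi=\d\xi_1\d\xi_2$ and side faces $\xi_2=0$. Double the block along its side faces, using $(\d U,-\varpi)$ on the mirror copy. Then double along the level faces, changing the sign of the 1-form but not of the 2-form. The resulting forms are closed, and near the seams they are smooth with positive product. By a partition of unity and averaging, choose an invariant metric, Euclidean away from the seams, in which they are Hodge duals.
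\end{proof}

\subsection{Proof of Proposition \ref{circles}}\label{s62}

On a spherical shell, the difference of two closed 1-forms, or of two closed 2-forms with equal flux, has a primitive depending linearly and continuously on it. Cutting off this primitive joins the two forms by a closed form. We call this \emph{splicing}. In this section $O(\cdot)$ has its usual meaning.
\smallskip

\noindent{\bf Step One: approximate solutions.} In oriented normal coordinates at $p_j$ we have $\la=\d P_j+O(|x|^2)$, with $P_j$ nondegenerate and trace-free. Choose $U_j$ from Lemma \ref{ell}, with coefficient $q_j$ and ellipse $K_j$.

If $\cI$ is trivial, then $K=\emptyset$, and we use one trivialization at all the $p_j$. By the Poincar\'e--Hopf theorem there are equally many zeros of index 1 and index 2. So we can arrange that
\begin{equation}\label{balance}
\textstyle\sum q_j=0 .
\end{equation}
If $\cI$ is nontrivial then $H_c^3(L\sm K;\cI)=0$, and no condition is needed. In both cases there is a closed $\cI$-valued 2-form $\varpi_*$ on the complement of $K$ and the $p_j$, which vanishes near $K$ and equals $q_j*_0\d|x|^{-1}$ near $p_j$. Here $*_0$ is the Euclidean Hodge star.

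Let $\ve>0$ be small and $r=\ve^{4/5}$. On $\{|x|\le r\}$ put
\[
\la^\ve=\d\bigl(\ve^2U_j(x/\ve)\bigr),\qquad\varpi^\ve=*_0\la^\ve .
\]
Outside the balls of radius $2r$ put $\la^\ve=\la$ and $\varpi^\ve=*\la+\ve^3\varpi_*$. On the shells between, the two definitions have equal fluxes and differ by $O(r^2+\ve^3r^{-2})$, and we splice them. This gives closed forms with values in a line bundle $\cI'$, and
\[
\nm{\la^\ve-*\varpi^\ve}_{L^2}\lesssim r^{7/2}+\ve^3r^{-1/2}\lesssim\ve^{5/2+1/10}.
\]

\noindent{\bf Step Two: moving the curves.} Put $K_0=K$, and omit the index $0$ throughout if $K=\emptyset$. Let $v=(v_0,\dots,v_n)$, where $v_j$ is a $C^1$ normal vector field along $K_j$, and let $\nm v$ be its $C^1$ norm. Fix a small $\tau>0$, to be chosen below, and suppose $\nm v\ll\tau$.

Define a $C^1$ diffeomorphism $\phi_v$ of $L$, using Fermi coordinates, as follows. For $j\ge1$, in the rescaled coordinates $x/\ve$, it translates points at distance $d$ from $K_j$ by $\ze(d/\tau)v_j$. Near $K_0$ it translates by $\ve^{5/2}\ze(d/\tau)v_0$.

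Near $K_j$ the metric is distorted by $O(\nm v/\tau)$, with an extra factor $\ve^{5/2}$ for $j=0$. On the $2\tau$-neighbourhoods of the curves, $\d U_j$ and $\la$ have $L^2$ norm $O(\tau^{3/2})$. Hence
\[
\nm{\phi_{v*}\la^\ve-*\phi_{v*}\varpi^\ve}_{L^2}\lesssim\ve^{5/2}e,\qquad e=\tau^{1/2}\nm v+\ve^{1/10}.
\]
Here and in Step Three the constants are independent of $\tau,v,\ve$.

Let $\la^v=\phi_{v*}\la^\ve+\d f$ have least $L^2$ norm, as $f$ runs over $H^1$ sections of the line bundle. It is closed and coclosed. Sections vanishing near the curves are dense in $H^1$, so $*\phi_{v*}\varpi^\ve$ is orthogonal to every $\d f$. Therefore
\begin{equation}\label{df}
\nm{\d f}_{L^2}\lesssim\ve^{5/2}e .
\end{equation}
After pulling back by $\phi_v$, we are minimizing a continuously varying norm on a fixed affine Hilbert space. So $\phi_v^*\la^v$ depends continuously on $v$ in $L^2$.
\smallskip

\noindent{\bf Step Three: transfer to fixed manifolds.} Let $j\ge1$. Fix a large ball $B$ in the coordinates $x/\ve$, and a shell in its interior which surrounds $K_j$. Let $(L_j,g_j)$ be given by Lemma \ref{double}. On $B$ we have $\ve^{-2}\la^v=\d U'$, where $U'=\phi_{v*}U_j+\ve^{-2}f$. This is harmonic for the metric $\ve^{-2}g$, which is Euclidean up to $O(\ve^2)$.

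As the line bundle is nontrivial on $B$, \eqref{df} and the Poincar\'e inequality bound $\ve^{-2}f$ in $H^1(B)$ by $O(e)$. By elliptic estimates, $U'-U_j=O(e)$ in every $C^k$ on the shell. Since $q_j\ne0$, we may multiply $U'$ by a constant $1+O(e)$ to make its flux equal to that of $U_j$.

On each of the four copies of $B$ in $L_j$, insert this function, the Hodge dual of its derivative, and the metric $\ve^{-2}g$. On the shell, join the functions and the metrics by a cutoff, splice the 2-forms, and then apply \eqref{adjust}. We obtain a smooth $\Z_2^2$-invariant metric $g_j(v)$ on $L_j$ with
\[
\nm{g_j(v)-g_j}_{C^k}\le C_ke .
\]
We also obtain an $L^2$ harmonic 1-form $\la_j(v)$ for it, in the original cohomology class, branched along the four copies of $\phi_v(K_j)$. Near these curves it is a constant multiple of $\la^v$.

For $j=0$ take $L_0=L$, and fix small shells around the $p_i$, independent of $\ve$. As $\cI$ is nontrivial, for each $i$ there is a fixed closed 2-form, vanishing near $K$, with flux $1$ around $p_i$ and $0$ around the other zeros. Subtract from $*\la^v$ the combination of these forms which cancels its fluxes. Then splice $\la^v$ and the corrected 2-form to $\la$ and $*\la$ inside the shells, and apply \eqref{adjust}.

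The metric changes only on a fixed compact set which avoids $K$ and the $p_i$. For small $\tau$, \eqref{df} gives $\la^v-\la=O(\ve^{5/2}e)$ there, in every $C^k$. So we obtain a metric with
\[
\nm{g_0(v)-g}_{C^k}\le C_k\ve^{5/2}e,
\]
and an $L^2$ harmonic form $\la_0(v)$ in the class $[\la]$, equal to $\la^v$ near $\phi_v(K)$. All the metrics $g_j(v)$ depend continuously on $v$ in $C^\infty$.
\smallskip

\noindent{\bf Step Four: a fixed point.} Apply Theorem \ref{don} to each $g_j(v)$. For $j\ge1$ the resulting link is $\Z_2^2$-invariant, by uniqueness. So it is described by one normal field $v_j'$ along $K_j$. For $j=0$ write it as the graph of $\ve^{5/2}v_0'$. Smooth dependence on the metric gives
\[
\nm{v'}_{C^2}\le Ce=C\tau^{1/2}\nm v+C\ve^{1/10}.
\]
Fix $\tau$ with $C\tau^{1/2}\le\frac12$. For small $\ve$, the continuous map $v\mapsto v'$ sends the ball $\nm v\le2C\ve^{1/10}$ into a compact subset of itself. By Schauder's theorem it has a fixed point $v$, which is smooth.

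At the fixed point, each $\la_j(v)$ is the form $\la'$ of Theorem \ref{don}, by uniqueness of $L^2$ harmonic representatives. So $\la^v$ is bounded and nondegenerate along all its branching curves. It has no other zeros in a fixed neighbourhood of $K$, or in fixed neighbourhoods of the $K_j$ in the coordinates $x/\ve$.
\smallskip

\noindent{\bf Step Five: absence of other zeros.} Let $\ve\to0$, so that $e\to0$. By \eqref{df} and elliptic estimates, $\la^v\to\la$ on compact sets avoiding $K$ and the $p_j$. In the same way $\ve^{-2}\la^v\to\d U_j$ on compact subsets of $\R^3\sm K_j$. These limits have no zeros.

It remains to consider the regions $C_1\ve\le|x|\le C_1^{-1}$, for a large fixed $C_1$. Near $p_j$, outside the ball $B$, the harmonic form $\la^v-\la$ has $L^2$ norm $O(\ve^{5/2})$, by Step One and \eqref{df}. Hence $|\la^v-\la|\lesssim\ve^{5/2}|x|^{-3/2}$, while $|\la|\gtrsim|x|$. So $\la^v$ has no zeros in these regions if $C_1$ is large. We take $\la'=\la^v$. \qed

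\subsection{Proof of the main theorem}\label{s63}

Apply Proposition \ref{circles} on each component of $L$ which contains a zero of $\la$ outside $K$. The resulting form $(K',\cI',\la')$ satisfies Assumption \ref{ass}. Theorem \ref{exist} and Proposition \ref{top} give part (a), and the claim about $\pi_1$. Part (c) follows by \S\ref{s21}. Also $b^0(L\sm K';\cI')=n_0$, which gives $b^2(N)$.

The double cover of a ball branched along an unknot is $S^2\times[-1,1]$. So the twisted cohomology of each ball minus its circle vanishes in degrees $0$ and $1$. On a component with $k\ge1$ zeros, the Mayer--Vietoris sequence for these balls becomes
\[
0\to H^0(L\sm K;\cI)\to\R^k\to H^1(L\sm K';\cI')\to H^1(L\sm K;\cI)\to0 .
\]
Summing over components gives $b^1(L\sm K';\cI')=b^1(L\sm K;\cI)+n-n_1$. With Proposition \ref{top} this gives $b^3(N)$, and proves Theorem \ref{main}. \qed

\section{Examples}\label{s7}

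Let $C$ be a compact Riemann surface and $q$ a holomorphic quadratic differential with simple zeros. For any conformal metric on $C$, the form $\Re\sqrt q$ is $\Z_2$-harmonic on the Riemannian product $S^1\times C$. It is nondegenerate along $S^1\times q^{-1}(0)$ and has no other zeros.

\begin{ex}
Take the simply connected orbifold $M=(T^3\times K3)/\Z_2^2$ of \cite[Ex.~7.3]{JK}, which has $b^2=0$ and $b^3=23$. Its singular set consists of four copies of $(S^1\times C)/\Z_2$ and four copies of $(S^1\times S^2)/\Z_2$, with locally product metrics. Here $C$ has genus 10, and $\Z_2$ acts on it by a free antiholomorphic involution $\iota$. The twisted 1-form $\d x$ on the circle factor has no zeros. Using it, the two kinds of component add $11$ and $1$ to $b^3$ respectively, and nothing to $b^2$.

The quadratic differentials with $\iota^*q=\bar q$ are a real form of $H^0(K_C^2)$, so a generic one has 36 simple zeros. Then $\Re\sqrt q$ descends to $(S^1\times C)/\Z_2$. The twisted $H^1$ of $S^1\times(C\sm q^{-1}(0))$ has dimension $18+36=54$. The lift of $\iota$ to the branched cover of $C$ exchanges holomorphic and antiholomorphic 1-forms, so the invariant part has dimension $27$.

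Use $\Re\sqrt q$ on $j$ of the four components $(S^1\times C)/\Z_2$, and $\d x$ on all the others. Theorem \ref{main} gives compact simply connected manifolds with holonomy $\Gt$ and
\[
b^2(N)=0,\qquad b^3(N)=71+16j,\qquad j=0,\dots,4 .
\]
The case $j=0$ is the resolution in \cite{JK}. Thus $M$ has at least five topologically distinct resolutions with holonomy $\Gt$. We do not claim that these Betti numbers are new.
\end{ex}

\section{Directions for future study}\label{s8}

\begin{enumerate}[(i)]
\item The best possible statement would ask only that $\la$ be nonzero on each component of $L$. Then $b^1>0$ on each component would suffice. We have not proved this. Our method needs a substitute for Lemma \ref{ell} at each degenerate zero, and such zeros cannot be removed by perturbing the metric of $L$ freely, since that metric is induced from $M$.
\item For the same reason, transversality has to be checked in each case. The examples of \S\ref{s7} have $K\ne\emptyset$ for $j>0$, but $n=0$. We have not verified the hypothesis for a particular orbifold with $n>0$. The real loci of \cite[\S7.5]{JK} and \cite{CPS} are natural places to look.
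\item We fix the size $\ve$ of the circles before letting $t\to0$. The conical singularities predicted in \cite[\S8(vi)]{JK} should appear when $\ve$ is decreased to the scale $t^2$ and beyond, where our estimates do not apply.
\item It would be interesting to combine branching with the more general isotropy groups of \cite{Maj}. Both \S\ref{s33} and \S\ref{s51} use the symmetry of the Eguchi--Hanson space, and would need replacing.
\end{enumerate}

\end{document}
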